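\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Bry}{Bry}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Claim}[equation]{Claim}
\theoremstyle{remark}
\newtheorem{Example}[equation]{Example}
\numberwithin{equation}{section}

\title[Spherically symmetric steady Ricci solitons]{On the classification of spherically symmetric steady Ricci solitons in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a complete, simply-connected, 4-dimensional steady gradient Ricci soliton with spherical symmetry either has non-negative curvature operator or is collapsed and diffeomorphic to $\IR^2\times S^2$.
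Nothing is assumed about its curvature or its asymptotics.
It follows that the only non-flat, non-collapsed examples are the Bryant soliton, the product of a line with the 3-dimensional Bryant soliton, and Lai's flying wings.
\end{abstract}

\maketitle

\section{Introduction}
Any construction of a Ricci flow with surgery in dimension~4 will need a description of the non-collapsed, ancient flows that model its singularities.
Bamler \cite{Bamler_pi1} started the study of these flows by proving that their fundamental groups are finite.
In dimension~3 much more is true: the Hamilton--Ivey estimate forces every such flow to have non-negative curvature, and the whole classification rests on this fact.
In dimension~4 it is false in general.
It is expected to hold for flows whose tangent flow at infinity is a round cylinder \cite[Conjecture~1.7]{Haslhofer}, by analogy with the theorem of Bamler and Lai for mean curvature flow \cite{BL_MCF}.

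Once non-negative curvature is granted, the models are known.
Fang \cite{Fang1,Fang2} and Deng \cite{Deng} treated steady solitons, and Li, Qu, Song and Wu \cite{LQSW} classified all 4-dimensional $\kappa$-solutions.
Less is known without it.
Bamler and Lai \cite{BL_RF} determined the asymptotics of cylindrical flows, and Chan and Lai \cite{ChanLai} proved that the Bryant soliton is the only steady soliton asymptotic to $\IR\times S^{n-1}$.
Neither result decides whether a steady soliton asymptotic to $\IR^2\times S^2$ must be non-negatively curved.
This case contains Lai's flying wings \cite{Lai}, which have cohomogeneity two, so their symmetry does not reduce the soliton equation to an ODE.
Even the work on $O(3)$-symmetric solitons \cite{MMS,HHS} takes a curvature sign as a hypothesis.

In this paper we answer the question for solitons with this symmetry, and we do so without any condition at infinity.
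The result is a counterpart for Ricci flow of the convexity theorem of Spruck and Xiao \cite{SX} for translators.
It does not settle the general conjecture: we neither remove the symmetry assumption nor treat ancient flows that are not solitons.
\bigskip

A \emph{steady soliton} will be a complete, connected Riemannian manifold $(M,g)$ with a function $u$ such that $\Ric=\nabla^2u$.
It generates an eternal Ricci flow whose time-slices are isometric to $g$.
As in \cite{Bamler_pi1}, we call it \emph{non-collapsed} if this flow has bounded curvature and its pointed Nash entropy is bounded from below.
A Riemannian 4-manifold is \emph{spherically symmetric} if it admits an isometric $SO(3)$-action whose principal orbits are 2-dimensional.
This holds for every non-trivial isometric $SO(3)$-action that has a fixed point.

Our main result is the following dichotomy.

\begin{Theorem}\label{Thm_main}
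Let $(M^4,g,u)$ be a simply-connected, spherically symmetric steady soliton.
Then one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item The action has a fixed point, the curvature operator is non-negative and bounded, and $g$ is $\kappa$-non-collapsed at all scales for a universal $\kappa>0$.
\item $M$ is equivariantly diffeomorphic to $\IR^2\times S^2$, and there is a constant $C$ such that $|B(x,r)|\leq Cr^3$ for all $x\in M$, $r\geq1$.
\end{enumerate}
\end{Theorem}

Alternative (a) places the soliton within the scope of \cite{Deng,LQSW}.
We write $\Bry^n$ for the $n$-dimensional Bryant soliton.
By \emph{Lai's solitons} we mean the non-rotational, $\mathbb{Z}_2\times O(3)$-symmetric solitons with positive curvature operator constructed in \cite{Lai}.

\begin{Theorem}\label{Thm_class}
Let $(M^4,g,u)$ be a spherically symmetric steady soliton that is non-collapsed or diffeomorphic to $\IR^4$.
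Then, up to scaling, $(M,g)$ is isometric to $\IR^4$, $\Bry^4$, $\IR\times\Bry^3$ or one of Lai's solitons.
\end{Theorem}

The next two examples show that alternative (b) occurs and that the dimension of the orbits matters.

\begin{Example}
The Riemannian Schwarzschild metric and Ivey's solitons \cite{Ivey} on $\IR^2\times S^2$ are spherically symmetric steady solitons.
All of them have some negative sectional curvature.
We do not know whether there are further examples of type (b).
\end{Example}

\begin{Example}
Appleton's soliton \cite{Appleton} on the line bundle of degree $4$ over $\mathbb{C}P^1$ is non-collapsed and invariant under an $SO(3)$-action with 3-dimensional principal orbits.
It is not among the solitons of Theorem~\ref{Thm_class}.
\end{Example}

By a \emph{singularity model} of a Ricci flow on a closed manifold we mean a complete, non-flat, smooth blow-up limit at a finite singular time.
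The following corollary puts no restriction on the initial curvature or on the location of the blow-up points.

\begin{Corollary}\label{Cor_models}
Consider a Ricci flow on a closed 4-manifold with spherically symmetric initial metric.
Every singularity model that is a steady soliton is, up to scaling, $\Bry^4$, $\IR\times\Bry^3$ or one of Lai's solitons.
\end{Corollary}

A pointwise pinching estimate alone cannot prove Theorem~\ref{Thm_main}, because the solitons of type (b) satisfy the same local equations as those of type (a).
The global input is the function $\ell=u+2\log w$ on the orbit space, where $w$ is the radius of the orbits.
We show that $\ell$ is strictly convex wherever $|\nabla\ell|<1$.
If this happens anywhere, then $\ell$ is proper and the Gauss--Bonnet theorem leads to (b).
Otherwise, the gradient flow of $\ell$ yields two a priori curvature bounds.
These are exactly what is needed for a weighted maximum principle, which shows that the isotropic curvature is non-negative.
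A pinching argument then finishes the proof.
This last step follows the pattern of Chen's local Hamilton--Ivey estimate \cite{Chen} and uses linear changes of the curvature operator of the kind introduced by B\"ohm and Wilking \cite{BW}; see \cite{ChoLi} for related estimates under uniformly positive isotropic curvature.
The formula for $\nabla^2\ell$ is the familiar constraint equation of 2-dimensional dilaton gravity.

\section{Proofs}
Until the end of the proof of Theorem~\ref{Thm_main}, $(M,g,u)$ is a simply-connected, spherically symmetric steady soliton.
After averaging, we may assume that $u$ is invariant.

Let $F\subset M$ be the fixed point set.
The isotropy representation at a point of $F$ is $\IR\oplus\IR^3$.
So $F$ has codimension~3 and $M\setminus F$ is simply-connected.
At a point of $M\setminus F$ the identity component of the isotropy group is a circle, and taking its axis defines an equivariant map $M\setminus F\to\IR P^2$.
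This map lifts to $S^2$.
Therefore
\[ M\setminus F=B\times S^2,\qquad g=g_B+w^2g_{S^2}, \]
where $B$ is a simply-connected surface and $g_{S^2}$ is the unit round metric.
The function $w$ extends continuously by zero to $F$, where $|\nabla w|\to1$.
We identify invariant functions on $M\setminus F$ with functions on $B$.

Recall that $R\geq0$ \cite{Chen} and that $R+|\nabla u|^2$ is constant.
If this constant is zero, then $g$ is Ricci flat.
By Birkhoff's theorem (see \cite[Chapter~9.J]{Besse}) it is then the Euclidean or the Schwarzschild metric, which satisfy (a) and (b), respectively.
So we may rescale and assume that
\[ R+|\nabla u|^2=1. \]

Let $k$ be the Gauss curvature of $B$ and set
\[ \varphi=\log w,\qquad \nu=\nabla\varphi,\qquad N=|\nu|^2,\qquad a=-w^{-1}\nabla_B^2w,\qquad b=w^{-2}-N. \]
Let $a_1\leq a_2$ be the eigenvalues of $a$.
In an adapted frame the curvature operator is diagonal, and its eigenvalues are the sectional curvatures $k,b,a_1,a_1,a_2,a_2$.
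Put
\[ S=k+b,\qquad T=a_1+a_2,\qquad\text{so that}\qquad R=2S+4T. \]
These curvature functions extend continuously to $F$, the curvature operator has the same form there, and $S=T$ on $F$.

Lastly, set $\ell=u+2\varphi$, $L=|\nabla\ell|$ and $\Delta_u=\Delta+\langle\nabla u,\nabla\,\cdot\,\rangle$.
The following identities hold on $M\setminus F$; they are verified in Appendix~\ref{appendix}.
\begin{gather}
\langle\nabla u,\nu\rangle=T+b,\qquad \Delta_u\varphi=w^{-2},\qquad \nabla S=-k\nabla u-2(S-T)\nu, \label{eq_first}\\
\nabla_B^2\ell=k\,g_B-2\,d\varphi\otimes d\varphi,\qquad L^2=1+4w^{-2}-2S, \label{eq_ell}\\
\Delta_ub=-2b^2-2|a|^2-2\langle\nabla b,\nu\rangle, \label{eq_b}\\
\Delta_uS=-2(k^2+b^2+T^2)+4(S-T)N, \label{eq_S}\\
\Delta_uT=-2|a|^2-2ST-2(S-T)N. \label{eq_T}
\end{gather}
The second identity in \eqref{eq_ell} can be rewritten as
\begin{equation}\label{eq_k}
2k=1+2w^{-2}+2N-L^2=4N+2b+1-L^2.
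\end{equation}
We will repeatedly use the maximum principle of Lemma~\ref{Lem_MP}, which requires no curvature bound.

\begin{proof}[Proof of Theorem~\ref{Thm_main}]
We begin with a gradient bound for $w$.

\begin{Claim}\label{Cl_b}
We have $b\geq0$, that is, $|\nabla w|\leq1$.
\end{Claim}

\begin{proof}
Let $v=-bw^2/(1+w^2)$ and $\eta=2/(1+w^2)$.
The function $v$ is continuous on $M$ and vanishes on $F$.
On $\{v>0\}$ we obtain from \eqref{eq_first}, \eqref{eq_b} that
\[ \Delta_uv\geq(2|b|+\eta w^{-2})v+2(\eta-1)\langle\nu,\nabla v\rangle. \]
Here $|\eta-1|\leq1$ and $N=w^{-2}+|b|\leq1+\eta w^{-2}+|b|$.
So the last term is at least
\[ -2|\nabla v|-(\eta w^{-2}+|b|)v-|\nabla v|^2/v. \]
Since $|b|\geq v$, we get $\Delta_uv\geq v^2-2|\nabla v|-|\nabla v|^2/v$, and Lemma~\ref{Lem_MP} gives $v\leq0$.
\end{proof}

By a \emph{flow line} we mean a solution of $\dot\gamma=-\nabla\ell$ in $B$, defined on its maximal interval $[0,t_+)$.
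Since $M$ is complete and $\ell\to-\infty$ at $F$, a flow line of finite length on which $\ell$ is bounded converges to a point of $B$.
In particular:
\begin{equation}\label{eq_star}
\text{if $L\geq1$ along a flow line, then $\ell$ is unbounded from below along it.}
\end{equation}
Indeed, otherwise $\int L^2\,dt<\infty$.
Then $t_+$ and the length would both be finite, and the flow line could be continued.

\begin{Claim}\label{Cl_proper}
Suppose that $L<1$ somewhere.
Then $F=\emptyset$, $B$ is diffeomorphic to $\IR^2$, and $\ell$ is proper and bounded from below. Its only critical point is a non-degenerate minimum.
\end{Claim}

\begin{proof}
By \eqref{eq_ell}, \eqref{eq_k} and Claim~\ref{Cl_b},
\[ \nabla_B^2\ell\geq(k-2N)g_B\geq\tfrac12(1-L^2)g_B. \]
So $\frac{d}{dt}L^2\leq-(1-L^2)L^2$ along flow lines.
If a flow line enters $\{L<1\}$, then $L$ decays exponentially from then on, and the flow line converges to a critical point in $B$.
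Every critical point is a non-degenerate local minimum.

Let $p$ be a critical point and let $U\subset B$ be its basin of attraction.
This is an open set diffeomorphic to $\IR^2$, and $\ell\geq\ell(p)$ on its closure.
A flow line starting on $\partial U\subset B$ remains in $\partial U$.
It cannot enter $\{L<1\}$, since this set is covered by open basins, each of which equals $U$ or is disjoint from it.
By \eqref{eq_star} there is no such flow line.
Hence $U=B$.
So $\ell$ is bounded from below, which forces $F=\emptyset$.

The part of the flow line from $x$ on which $L\geq\frac12$ has length at most $2(\ell(x)-\ell(p))$.
On the remaining part $\frac{d}{dt}L\leq-\frac38L$, so it has length at most $\frac43$.
Thus $\ell$ is proper.
\end{proof}

\begin{Claim}\label{Cl_volume}
If $L<1$ somewhere, then (b) holds.
\end{Claim}

\begin{proof}
It remains to bound the volume.
For $c>\min\ell$ the set $D=\{\ell\leq c\}\subset B$ is a closed disk.
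If $e$ is the unit tangent of $\partial D$, then $\partial D$ has geodesic curvature $(k-2\langle\nu,e\rangle^2)/L$.
By \eqref{eq_ell} and the Gauss--Bonnet theorem,
\[ \int_{\partial D}L=\int_D\Delta_B\ell=\int_D(2k-2N)\leq4\pi-\int_{\partial D}\frac{2k-4N}{L}. \]
Now \eqref{eq_k} gives $L^2+2k-4N=1+2b\geq1$.
Therefore
\begin{equation}\label{eq_coarea}
\int_{\{\ell=c\}}\frac1L\leq4\pi\qquad\text{for all}\quad c>\min\ell.
\end{equation}

Consider a ball $B(x,r)\subset M$ with $r\geq1$, and recall that $u$ and $w$ are 1-Lipschitz.
If $w(x)>10r$, then $w/w(x)\in[0.9,1.1]$ on the ball.
So the ball meets each orbit in a set of area at most $Cr^2$, and $\ell$ varies by at most $Cr$ on it.
By \eqref{eq_coarea} and the coarea formula its volume is at most $Cr^3$.

If $w(x)\leq10r$, then on the ball we have $\ell\leq u(x)+Cr$ and
$w^2=e^{\ell-u}\leq\min\{121r^2,e^{\ell-u(x)+r}\}$.
In this case \eqref{eq_coarea} gives
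\[ |B(x,r)|\leq16\pi^2\int_{-\infty}^{u(x)+Cr}\min\big\{121r^2,e^{c-u(x)+r}\big\}\,dc\leq Cr^3.\qedhere \]
\end{proof}

From now on we assume that $L\geq1$ everywhere.
Our aim is to prove (a).

\begin{Claim}\label{Cl_bounds}
We have $S\leq2w^{-2}$ and $S\leq\frac12$.
\end{Claim}

\begin{proof}
By \eqref{eq_ell}, the first bound is equivalent to $L\geq1$.
The second is equivalent to $\rho:=\frac14w^2L^2\geq1$.
Put $\psi=\langle\nu,\nabla\ell\rangle/L$.
Then $\psi^2\leq N$ and $|L-2\psi|\leq|\nabla u|\leq1$.
Along a flow line, \eqref{eq_ell} and \eqref{eq_k} give
\begin{align*}
-\frac{d}{dt}\log\rho=2L\psi+2k-4\psi^2
&\geq1+2w^{-2}-\tfrac12L^2-\tfrac12(L-2\psi)^2\\
&\geq2w^{-2}(1-\rho).
\end{align*}
That is, $-\dot\rho\geq\frac12(1-\rho)L^2$.
If $\rho<1$ at the initial point, then $\rho$ decreases and $\int L^2\,dt<\infty$.
This contradicts \eqref{eq_star}.
\end{proof}

The main step is to show that $T\geq0$.
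On the open set $\Omega=\{T<0\}\setminus F$ consider the scale-invariant functions
\[ q=-w^2T,\qquad s=w^2S,\qquad \sigma=s-1,\qquad y=|\nabla w|^2,\qquad K=w^2k=\sigma+y. \]
The bound $R\geq0$ and Claims~\ref{Cl_b}, \ref{Cl_bounds} imply
\begin{equation}\label{eq_range}
0<q\leq\tfrac12s\leq1,\qquad 0\leq y\leq1,\qquad \xi:=w^2|\nabla u|^2=w^2-2s+4q\geq4q.
\end{equation}
By \eqref{eq_first} we have
\begin{equation}\label{eq_grad_s}
\nabla s=-K\nabla u-2q\nu,\qquad w^2\langle\nabla u,\nu\rangle=1-y-q.
\end{equation}
Consequently
\begin{equation}\label{eq_CS}
w^2|\nabla s|^2=K^2\xi+4Kq(1-y-q)+4q^2y,\qquad y\xi\geq(1-y-q)^2.
\end{equation}
Define the weight $G=2-\sigma^2\in[1,2]$, the quotient $Q=q/G\in(0,1]$ and the operator $\LL=\Delta_u-4\langle\nu,\nabla\,\cdot\,\rangle$.

\begin{Claim}\label{Cl_Q}
On $\Omega$ we have
\[ \LL Q+2\langle\nabla\log G,\nabla Q\rangle\geq\frac{Q^2}{2w^2}. \]
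\end{Claim}

\begin{proof}
For any invariant function $v$, \eqref{eq_first} gives
\begin{equation}\label{eq_conj}
\LL(w^2v)=w^2\big(\Delta_uv+2(b-N)v\big).
\end{equation}
We apply this to $-T$ and $S$.
By \eqref{eq_S}, \eqref{eq_T} and $2|a|^2\geq T^2$,
\[ w^2\LL q\geq q^2-2Kq+2sy,\qquad w^2\LL s=-2E, \]
where $E:=K(K-1+y)+q^2-sy-2qy$.
Since $\LL G=-2\sigma\LL s-2|\nabla s|^2$, it follows that
\[ G\LL Q+2\langle\nabla G,\nabla Q\rangle=\LL q-Q\LL G\geq\frac{Q}{w^2}\DD, \]
where
\[ \DD:=G\Big(q-2K+\frac{2sy}{q}\Big)-4\sigma E+2w^2|\nabla s|^2. \]
So it suffices to show that $\DD\geq\frac12q$.

\medskip
\emph{Case 1: $\sigma\leq0$.}
Then $K\leq y$, so the first term of $\DD$ is at least $G(q+2y)$.
If $K\leq0$, then $K(K-1+y)\geq0$.
If $K>0$, then $1-y=s-K\leq s$, so $K(K-1+y)\geq-sy$.
Using $2q\leq s$, we get $E\geq-3sy$ in both cases.
Hence
\[ \DD\geq Gq+\big(2G-12s(1-s)\big)y=Gq+(2-8s+10s^2)y\geq q. \]

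\emph{Case 2: $0\leq\sigma\leq1$.}
Substituting $K=\sigma+y$ gives $E=\sigma^2-\sigma+q^2+2y(\sigma+y-1-q)$, and then \eqref{eq_CS} gives
\begin{align*}
\DD={}&G(q-2\sigma)+4\sigma^2(1-\sigma)-4\sigma q^2+8\sigma q(1-q)+2(\sigma+y)^2\xi\\
&+y\Big(\frac{2Gs}{q}-2G-8\sigma(\sigma+y-1)+8q-8qy\Big).
\end{align*}
We estimate the three parts of $2(\sigma+y)^2\xi$ using \eqref{eq_range} and \eqref{eq_CS}:
\[ 2\sigma^2\xi+4\sigma y\xi+2y^2\xi\geq8\sigma^2q+4\sigma(1-q-y)^2+8qy^2. \]
After collecting terms, we arrive at
\begin{align*}
\DD\geq{}&\Big[Gq+2\sigma^3+4\sigma^2(1-\sigma)-8\sigma q(q-\sigma)\Big]\\
&+y\Big[\frac{2Gs}{q}+8sq-2G-8\sigma^2-4\sigma y\Big].
\end{align*}
The second bracket is non-negative, because
\[ \frac{2Gs}{q}+8sq\geq8s\sqrt G\geq8+8\sigma\geq4+6\sigma^2+4\sigma\geq2G+8\sigma^2+4\sigma y. \]
For the first bracket, note that $q-\sigma\leq\frac12(1-\sigma)$, so $8\sigma(q-\sigma)\leq1$.
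It is therefore at least $(1-\sigma^2)q+2\sigma^3$.
This is at least $\frac12q$: use the first summand if $\sigma^2\leq\frac12$ and the second one otherwise.
\end{proof}

\begin{Claim}\label{Cl_PIC}
We have $T\geq0$ and $S\geq0$ on $M$.
\end{Claim}

\begin{proof}
Suppose that $\Omega\neq\emptyset$.
Let $\theta_*=\sup_\Omega Q\in(0,1]$ and choose $\theta\in(0,\theta_*)$ with $34(\theta_*-\theta)\leq\frac14\theta^2$.
Set $v=w^{-2}(Q-\theta)_+$ on $\Omega$ and $v=0$ elsewhere.
We have $Q\leq q\leq\frac12w^2S\leq\frac14w^2$.
So $v$ vanishes near $F$ and is continuous on $M$.

Since $q\leq\min\{1,\frac14w^2\}\leq\frac12w$ and $|K|\leq2$, \eqref{eq_grad_s} implies $|\nabla s|\leq3$ and $|\langle\nu,\nabla s\rangle|\leq4w^{-2}$.
Hence $|\nabla\log G|\leq6$ and $|\langle\nu,\nabla\log G\rangle|\leq8w^{-2}$.
On $\{v>0\}$ we insert $Q=\theta+w^2v$ into Claim~\ref{Cl_Q} and use \eqref{eq_conj}.
This gives
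\[ \Delta_uv+12|\nabla v|\geq\frac{\theta^2}{2w^4}-\frac{34v}{w^2}\geq\frac{\theta^2}{4w^4}\geq\frac{\theta^2}{4}v^2. \]
Lemma~\ref{Lem_MP} shows that $v\leq0$, which contradicts $\theta<\theta_*$.
So $T\geq0$ on $M\setminus F$, and hence on $M$.

Since $S=T$ on $F$, the set $\{S<0\}$ is disjoint from $F$.
On this set \eqref{eq_S} gives $\Delta_u(-S)\geq2(k^2+b^2)\geq S^2$.
Another application of Lemma~\ref{Lem_MP} gives $S\geq0$.
\end{proof}

We now pass from Claim~\ref{Cl_PIC} to a bound on the full curvature operator.
Recall that $\Delta_u\Rm=-2\Rm'$, where $\Rm'=\Rm^2+\Rm^\#$ is Hamilton's quadratic expression.
For curvature operators of our form, $\Rm'$ is diagonal in the same frame, with entries
\[ k'=k^2+2a_1a_2,\quad b'=b^2+|a|^2,\quad a_1'=a_1^2+ka_2+ba_1,\quad a_2'=a_2^2+ka_1+ba_2. \]
We extend the notation $'$ linearly.
With $h=\frac12R=S+2T$ we have
\begin{equation}\label{eq_ODE}
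T'=|a|^2+ST,\qquad h'=(k+T)^2+(b+T)^2+(a_2-a_1)^2.
\end{equation}
For $\la>0$ put
\[ \omega=\frac1{1+2\la},\qquad \alpha=\la\omega,\qquad \beta=2\alpha\la. \]
Then $\omega=1-2\alpha$, $\alpha+\beta=\la$ and $\omega\beta=2\alpha^2$.
Consider the operator
\[ \Rm_\la=\omega\big(\Rm+\la\Ric\wedge g+\la^2R\id\big), \]
where $\Ric\wedge g$ is normalized to have eigenvalue $\Ric_{ii}+\Ric_{jj}$ on $e_i\wedge e_j$ in an eigenframe of $\Ric$.
The eigenvalues of $\Rm_\la$ are
\[ Y_k=k+2\alpha T+\beta h,\qquad Y_b=b+2\alpha T+\beta h,\qquad Y_i=a_i+\la h-\alpha T\quad(i=1,2). \]

\begin{Claim}\label{Cl_ODE}
Consider an algebraic curvature operator of our form with $S,T\geq0$, $h=1$ and $\Rm_\la\geq0$.
If one of the eigenvalues $Y$ of $\Rm_\la$ vanishes, then $Y'>0$.
\end{Claim}

\begin{proof}
Note that $0\leq T\leq\frac12$.
Write $x=-a_1$ and $m=k+T$.
Then $a_2=T+x$ and $b+T=1-m$, and \eqref{eq_ODE} becomes
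\[ T'=T-T^2+2x(T+x),\qquad h'=1-2m+2m^2+(T+2x)^2. \]
Since $b',T'\geq0$ and $h'>0$, we always have $Y_b'>0$.
If $Y_2=0$, then $a_1=a_2$.
So it suffices to consider $Y_1$ and $Y_k$.

Suppose that $Y_1=0$, so $x=\la-\alpha T$ and $T+2x=2\la+\omega T$.
We have $a_1'=x^2+m(T+2x)-T^2-x$, and therefore
\[ Y_1'=2\la m^2+\omega Tm+\omega x^2-(1-\alpha)T^2-2\alpha xT+\la(2\la+\omega T)^2. \]
Write $m=\omega T+z$, so that $z=Y_k-\beta\geq-2\alpha\la$.
Then
\[ Y_1'=4\la^3+\alpha\la+2\la z^2+\omega\alpha^2T^2+T\big((1+2\alpha)z+2\alpha\la-2\alpha^2\big). \]
The last parenthesis is at least $-2\alpha^2(1+2\la)=-2\alpha\la$.
Since $T\leq\frac12$, we obtain $Y_1'\geq4\la^3$.

Suppose now that $Y_k=0$, so $k=-2\alpha T-\beta$ and $m=\omega T-\beta$.
We have
\[ Y_k'=k^2+2\alpha(T-T^2)+\beta(1-2m+2m^2+T^2)+(4\la-2)\,x(T+x). \]
If $\la\geq\frac12$, we use $x(T+x)\geq-\frac14T^2$ and $T-T^2\geq T^2$ to get
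\[ Y_k'\geq\tfrac12\beta+(2\alpha+\beta-\la+\tfrac12)T^2>0. \]
If $\la\leq\frac12$, we use $-\frac12T\leq x\leq\la-\alpha T$, which gives $x(T+x)\leq\la^2+\alpha T-\alpha(1-\alpha)T^2$.
Expanding in powers of $T$, we find
\[ Y_k'\geq\big(3\beta^2+2\beta^3+4\la^2\beta\big)+4\alpha\beta(1+\omega)T+4\omega\alpha^2T^2>0.\qedhere \]
\end{proof}

\begin{Claim}\label{Cl_Rm}
We have $\Rm\geq0$.
\end{Claim}

\begin{proof}
Let $\Lambda$ be the set of $\la>0$ such that $\Rm_\la\geq0$ on all of $M$.
The operator $\Rm_\la$ depends linearly and equivariantly on $\Rm$.
So if $Y$ denotes its smallest eigenvalue, then $\Delta_u(-Y)\geq2Y'$ in the barrier sense.
By Lemma~\ref{Lem_MP}, we have $\la\in\Lambda$ as soon as $Y'\geq cY^2$ on $\{Y<0\}$ for some $c>0$.

Since $ST\geq0$, \eqref{eq_ODE} gives $h'\geq k^2+b^2+2|a|^2\geq c|\Rm|^2$.
So $Y'\geq(c\beta-C)|\Rm|^2$, which shows that all large $\la$ lie in $\Lambda$.

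Suppose that $\la_*=\inf\Lambda>0$.
Then $\la_*\in\Lambda$.
The trace of $\Rm_{\la_*}$ is a positive multiple of $h$.
So $\Rm=0$ wherever $h=0$, and elsewhere $\Rm/h$ lies in the compact set of operators described in Claim~\ref{Cl_ODE} for $\la=\la_*$.
By that claim and compactness, there are $c>0$ and $\la<\la_*$ such that every negative eigenvalue $Y$ of $\Rm_\la$ satisfies $Y'\geq ch^2$.
As $|Y|\leq Ch$, we obtain $\la\in\Lambda$, a contradiction.
Hence $\inf\Lambda=0$, and the claim follows by letting $\la\to0$.
\end{proof}

Since $R\leq1$, the curvature is bounded.
If $F$ were empty, then $B$ would be complete and $w$ would be a positive concave function on it.
So $w$ would be constant, which contradicts $\Delta_u\varphi=w^{-2}$.
One assertion of (a) remains.

\begin{Claim}
If $|\Rm|\leq r^{-2}$ on $B(x,r)$, then $|B(x,r)|\geq\kappa r^4$.
\end{Claim}

\begin{proof}
Let $\Sigma\ni x$ be the fixed point set of a circle subgroup.
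It is a complete, totally geodesic surface with $k\geq0$, made up of $F$ and two copies of $B$.
It is non-compact, because $\Delta_uu=1$ shows that $M$ is non-compact.
By Cohn-Vossen's inequality, $\int_Bk\leq\pi$.
A simple geodesic loop in $B$ would bound a disk of total curvature greater than $\pi$, so there is no such loop.

On $B(x,r)\cap\{0<w\leq\frac14r\}$ we have $|\nabla w|^2=1-w^2b\geq\frac34$.
Following $\nabla w$ if necessary, we find a point $x'\in\Sigma$ with $d(x,x')\leq\frac13r$ and $w(x')\geq\frac14r$.
The ball $B_\Sigma(x',\frac14r)$ lies in one copy of $B$ and satisfies $k\leq r^{-2}$.
By Klingenberg's lemma, the injectivity radius of $\Sigma$ at $x'$ is at least $\frac14r$.
So $B_\Sigma(x',\frac18r)$ has area at least $cr^2$, and $w\geq\frac18r$ on it.
The disks of radius $\frac18r$ in the orbits through its points fill a subset of $B(x,r)$ of volume at least $\kappa r^4$.
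\end{proof}

This completes the proof of Theorem~\ref{Thm_main}.
\end{proof}
\bigskip

Next, we derive the classification.

\begin{proof}[Proof of Theorem~\ref{Thm_class}]
The action lifts to an $SU(2)$-action on the universal cover $\widetilde M$.
Every point is fixed by a circle subgroup, hence by $-1$, so $\widetilde M$ is spherically symmetric.

If $M$ is diffeomorphic to $\IR^4$, then alternative (b) of Theorem~\ref{Thm_main} is excluded by topology.
If $M$ is non-collapsed, we use \cite[Theorem~6.2]{Bamler_entropy}: the ball of radius $\sqrt{2H_4\tau}$ around an $H_4$-center at time $-\tau$ has volume at least $c\,e^{\mathcal N(\tau)}\tau^2$, where $\mathcal N$ is the pointed Nash entropy.
So $M$, and hence $\widetilde M$, contains balls of arbitrarily large radius $r$ and volume at least $cr^4$.
Again (b) is excluded.

Thus $\widetilde M$ is flat or generates a non-compact $\kappa$-solution.
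By \cite[Theorem~1.5]{LQSW}, which relies on \cite{Deng} for the steady case, a simply-connected, non-compact, 4-dimensional $\kappa$-solution is, up to scaling and time-shift, one of the following:
$\IR^2\times S^2$, $\IR\times S^3$, the product of $\IR$ with Perelman's 3-dimensional oval, $\IR\times\Bry^3$, $\Bry^4$, or one of Lai's solitons.
The first three become singular in finite time, so they do not occur.

It remains to show that a non-collapsed $M$ is simply-connected.
By \cite[Theorem~1.1]{Bamler_pi1}, $\pi_1(M)$ is finite.
In each of the remaining models, the set on which $R$ is maximal is a point, a line or all of $\IR^4$.
A finite group of isometries has a fixed point in this set.
Since $\pi_1(M)$ acts freely, it is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor_models}]
A singularity model that is a steady soliton has bounded curvature \cite[Theorem~1]{CFSZ}, so it is non-collapsed \cite[Section~1]{Bamler_pi1}.
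The original flow remains spherically symmetric, and away from $F$ it is locally a warped product.
The function $y=|\nabla w|^2$ equals $1$ on $F$ and satisfies
\[ (\partial_t-\Delta)y=2w^{-2}y(1-y)-2w^2|a|^2-2\langle\nabla y,\nu\rangle. \]
So $|\nabla w|$ is uniformly bounded along the flow.

Suppose that the rescaled values of $w$ at the blow-up points tend to infinity along a subsequence.
Then $\nu\to0$ and $b\to0$ locally uniformly after rescaling, so the tangent planes of the orbits converge to a parallel, flat distribution.
The universal cover of the model is then the product of $\IR^2$ with a non-flat 2-dimensional steady soliton, that is, with the cigar.
Its balls have volume $O(r^3)$, which is impossible, as in the previous proof.

So the rescaled values of $w$ stay bounded.
The Killing fields that generate the action then subconverge, and they define an isometric $SO(3)$-action on the model with orbits of dimension at most~2.
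This action is non-trivial: otherwise $w\to0$ on a ball on which the curvature stays bounded, whereas $|\nabla w|^2=1-w^2b\to1$ there.
Now Theorem~\ref{Thm_class} applies.
\end{proof}

\appendix
\section{Justification of the identities and of the maximum principle}\label{appendix}
The Ricci tensor of $g_B+w^2g_{S^2}$ equals $kg_B+2a$ on $TB$ and has eigenvalue $T+b$ on the orbits.
So the soliton equation reads
\[ \nabla_B^2u=kg_B+2a,\qquad \langle\nabla u,\nu\rangle=T+b. \]
Since $\nabla_B^2\varphi=-a-d\varphi\otimes d\varphi$, the first identity in \eqref{eq_ell} follows.
The second follows from $L^2=1-R+4(T+b)+4N$.
On invariant functions $\Delta_u=\Delta_B+\langle\nabla\ell,\nabla\,\cdot\,\rangle$, so
\[ \Delta_u\varphi=-T-N+(T+b+2N)=w^{-2}. \]
Differentiating the second identity in \eqref{eq_ell} and using the first gives the formula for $\nabla S$ in \eqref{eq_first}.
In the same way, differentiating $b=w^{-2}-N$ and $T=\langle\nabla u,\nu\rangle-b$ gives
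\begin{gather*}
\nabla b=2a(\nu)-2b\nu,\qquad \nabla T=-a(\nabla u)+(S-T)\nu,\\
\nabla k=\nabla S-\nabla b=-k\nabla u-2(k-T)\nu-2a(\nu).
\end{gather*}

As $\Ric-\nabla^2u=0$, Bochner's formula on $M$ yields
\[ \Delta_uN=2|a+d\varphi\otimes d\varphi|^2+4N^2-4w^{-2}N. \]
Subtracting this from $\Delta_uw^{-2}=-2w^{-4}+4w^{-2}N$ gives \eqref{eq_b}.
Next, we take the weighted divergence of the formula for $\nabla S$ and use $\Delta_uu=1$:
\begin{align*}
\Delta_uS&=-k-\langle\nabla k,\nabla u\rangle-2(S-T)w^{-2}-2\langle\nabla(S-T),\nu\rangle\\
&=-kR+(4k-2T)(T+b)-2(S-T)b+4(S-T)N.
\end{align*}
This is \eqref{eq_S}.
Finally, \eqref{eq_T} follows from \eqref{eq_S}, $R=2S+4T$ and
\[ \Delta_uR=-2|\Ric|^2=-4k^2-8kT-8|a|^2-4(T+b)^2. \]

The following lemma is a standard cutoff argument.

\begin{Lemma}\label{Lem_MP}
Let $(M^4,g,u)$ be a steady soliton with $|\nabla u|\leq1$, and let $c,C>0$.
Suppose that a continuous function $v$ on $M$ satisfies
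\[ \Delta_uv\geq cv^2-C|\nabla v|-C|\nabla v|^2/v \]
on $\{v>0\}$ in the barrier sense.
Then $v\leq0$.
\end{Lemma}

\begin{proof}
Let $d$ be the distance from a fixed point.
Since $\Ric-\nabla^2u=0$ and $|\nabla u|\leq1$, we have $\Delta_ud\leq3/d+1$ in the barrier sense \cite[Theorem~1.1]{WW}.
Fix a smooth, non-increasing function $\zeta$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$.
For $r\geq1$ set $\chi=\zeta(d/r)^2$.
Then $|\nabla\chi|^2\leq C'\chi/r^2$ and $\Delta_u\chi\geq-C'/r$.
At a positive maximum of $\chi v$, after replacing $v$ and $d$ by barriers, we have $\nabla v=-v\nabla\chi/\chi$ and
\[ 0\geq\Delta_u(\chi v)\geq c\chi v^2-C''v/r. \]
So $\chi v\leq C''/(cr)$ everywhere, and we let $r\to\infty$.
\end{proof}

\begin{thebibliography}{LQSW26}
\bibitem[App17]{Appleton} A. Appleton, \emph{A family of non-collapsed steady Ricci solitons in even dimensions greater or equal to four}, preprint (2017).
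\bibitem[Bam20]{Bamler_entropy} R. H. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, preprint (2020).
\bibitem[Bam21]{Bamler_pi1} R. H. Bamler, \emph{On the fundamental group of non-collapsed ancient Ricci flows}, preprint (2021).
\bibitem[BL25]{BL_MCF} R. H. Bamler and Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.
\bibitem[BL26]{BL_RF} R. H. Bamler and Y. Lai, \emph{Cylindrical Ricci flows and the PDE--ODI principle}, arXiv:2611.29246.
\bibitem[Bes87]{Besse} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem[BW08]{BW} C. B\"ohm and B. Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008).
\bibitem[CL26]{ChanLai} P.-Y. Chan and Y. Lai, \emph{Uniqueness of the Bryant soliton via the positive mass theorem}, arXiv:2611.31081.
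\bibitem[Che09]{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).
\bibitem[CL23]{ChoLi} J. H. Cho and Y. Li, \emph{Ancient solutions to the Ricci flow with isotropic curvature conditions}, Math. Ann. 387 (2023).
\bibitem[CFSZ20]{CFSZ} B. Chow, M. Freedman, H. Shin and Y. Zhang, \emph{Curvature growth of some 4-dimensional gradient Ricci soliton singularity models}, arXiv:1903.09181.
\bibitem[Den26]{Deng} Y. Deng, \emph{Classification of four-dimensional $\kappa$-noncollapsed steady gradient Ricci solitons with nonnegative sectional curvature}, arXiv:2611.39905.
\bibitem[Fan26a]{Fang1} H. Fang, \emph{$O(3)$-symmetry of four-dimensional steady Ricci solitons}, arXiv:2610.36563.
\bibitem[Fan26b]{Fang2} H. Fang, \emph{Symmetry and uniqueness of four-dimensional steady Ricci solitons}, arXiv:2612.01639.
\bibitem[HHS26]{HHS} D. Han, A. G. Hebbar and N. \v{S}e\v{s}um, \emph{Geometry of symmetric 4d steady solitons}, arXiv:2611.40481.
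\bibitem[Has24]{Haslhofer} R. Haslhofer, \emph{On $\kappa$-solutions and canonical neighborhoods in 4d Ricci flow}, J. Reine Angew. Math. (2024).
\bibitem[Ive94]{Ivey} T. Ivey, \emph{New examples of complete Ricci solitons}, Proc. Amer. Math. Soc. 122 (1994).
\bibitem[Lai24]{Lai} Y. Lai, \emph{A family of 3D steady gradient solitons that are flying wings}, J. Differential Geom. 126 (2024).
\bibitem[LQSW26]{LQSW} W.-Q. Li, Y. Qu, X. Song and L. Wu, \emph{On the classification of four-dimensional $\kappa$-solutions to the Ricci flow}, arXiv:2612.33116.
\bibitem[MMS23]{MMS} Z. Ma, H. Mahmoudian and N. \v{S}e\v{s}um, \emph{Unique asymptotics of steady Ricci solitons with symmetry}, preprint (2023).
\bibitem[SX20]{SX} J. Spruck and L. Xiao, \emph{Complete translating solitons to the mean curvature flow in $\IR^3$ with nonnegative mean curvature}, Amer. J. Math. 142 (2020).
\bibitem[WW09]{WW} G. Wei and W. Wylie, \emph{Comparison geometry for the Bakry--Emery Ricci tensor}, J. Differential Geom. 83 (2009).
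\end{thebibliography}

\end{document}
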